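\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ii}{\mathrm i}
\newcommand{\ot}{\overline{\otimes}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Dirichlet means on noncommutative $L_p$-spaces]
{Dirichlet means on noncommutative $L_p$-spaces: groups of polynomial growth and circular sums}
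\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L52; Secondary 42B08, 43A50, 20F69}
\keywords{Carleson's theorem, Luzin's conjecture, Maximal inequalities, Almost uniform convergence, Nilpotent groups, Quantum tori}

\begin{abstract}
We determine the groups of polynomial growth on whose von Neumann algebras Carleson's theorem holds. The Fourier sums over word balls converge bilaterally almost uniformly for all square integrable elements if and only if the group is virtually abelian. For every other group of polynomial growth, and every finite symmetric generating set, they diverge for some element of the reduced $C^*$-algebra and satisfy no weak type maximal inequality.

The same method disproves the analogue of Luzin's conjecture on circular sums, both on every irrational quantum $2$-torus and for continuous operator-valued functions of two variables. The disc may be replaced by any convex body, in any dimension, that is not a polytope.
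\end{abstract}

\maketitle

\section{Introduction and main results}

In a von Neumann algebra, almost everywhere convergence is replaced by Lance's almost uniform (a.u.) convergence \cite{Lan} or by its weaker bilateral version (b.a.u.). The corresponding maximal norms were introduced by Pisier \cite{Pis} and Junge \cite{Jun}, and the basic maximal inequalities \cite{Jun,JX} concern positive maps. Hong, Lai and Xu \cite{HLX} went beyond positivity by treating truncated singular integrals, and that line of work has recently reached kernels with very little regularity \cite{CL,HWWX}. The introduction of \cite{HLX} names a second non-positive family for which maximal inequalities were missing, the Dirichlet means. This family is the subject of the present paper.

The classical model is Carleson's theorem \cite{Car}, which extends to sums over the dilates of a polytope by an argument of Fefferman \cite{Fef}. Luzin's conjecture asserts the same for the spherical sums of functions in $L_2(\T^d)$, $d\ge2$; see \cite{AIN}. As far as we know it is open, although counterexamples for non-flat metrics have appeared \cite{Man}. Di Plinio \cite{DP} has proved Carleson's theorem for functions of one variable with values in any UMD space. That result gives pointwise convergence in the norm of the target, which is a different notion from b.a.u. convergence.

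On the noncommutative side, Chen, Xu and Yin \cite{CXY} proved that on quantum tori the Bochner--Riesz means of any positive order converge b.a.u. on $L_2$. Hong, Wang and Wang \cite{HWW} proved that the Fej\'er means built from the word balls of a $2$-step nilpotent group converge b.a.u. on $L_p$ for $p>3/2$. They also showed that every countable amenable group has \emph{some} exhaustion by finite sets along which the Dirichlet means converge a.u. on $L_2$. These results do not cover the Dirichlet means along the balls themselves.

\medskip

Let $\Gamma$ be a group with a finite symmetric generating set, and let $|\cdot|$ be the word length. We write $\lambda$ for the left regular representation, and $C_r^*(\Gamma)\subset VN(\Gamma)$ for the $C^*$-algebra and the von Neumann algebra that it generates. The Dirichlet means of $f\in L_1(VN(\Gamma))$ are
$$S_Rf=\sum_{|\gamma|\le R}\hat f(\gamma)\lambda(\gamma),\qquad R>0 .$$
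For $\Gamma=\Z$ with generators $\pm1$, these are the usual partial sums. Our first result decides when Carleson's theorem holds for a group of polynomial growth. The notions that it uses are recalled in Section 2.

\begin{thm}\label{t1}
Let $\Gamma$ be a group of polynomial growth, with any finite symmetric generating set. The following assertions are equivalent.
\begin{enumerate}[\rm(i)]
\item $\Gamma$ is virtually abelian.
\item $(S_R)_{R>0}$ is of strong type $(2,2)$, and $S_Rf\to f$ a.u. for every $f\in L_2(VN(\Gamma))$.
\item $(S_R)_{R>0}$ is of weak type $(p,p)$ for some $1\le p<\infty$.
\item $S_Rf\to f$ b.a.u. for every $f\in C_r^*(\Gamma)$.
\end{enumerate}
Moreover, if $\Gamma$ is torsion-free, nilpotent and not abelian, there is $f\in C_r^*(\Gamma)$ such that
\begin{equation}\label{div}
\limsup_{R\to\infty}\|e(S_Rf)e\|_\infty=\infty\quad\text{for every projection } e\ne0 .
\end{equation}
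\end{thm}

In a commutative algebra, \eqref{div} means unbounded divergence almost everywhere. On the discrete Heisenberg group, therefore, a ``continuous function'' can behave as badly as Kolmogorov's integrable function does on the circle.

\medskip

We next consider Fourier series indexed by $\Z^d$. Let $\theta$ be a real skew-symmetric $d\times d$ matrix. The quantum torus $\mathcal A_\theta\subset L_\infty(\T^d_\theta)$ is generated by unitaries satisfying $\lambda(k)\lambda(l)=e^{\pi\ii\langle k,\theta l\rangle}\lambda(k+l)$. For a compact convex set $\Omega\subset\R^d$ with $0$ in its interior, put
$$S_Rf=\sum_{k\in R\Omega\cap\Z^d}\hat f(k)\lambda(k).$$
We use the same notation for the partial sums of operator-valued functions on $\T^d$, and for the partial Fourier integrals over $R\Omega$ on $\R^d$. The hyperfinite $\mathrm{II}_1$ factor is denoted by $\cR$.

\begin{thm}\label{t2}
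Let $d\ge2$, and suppose that $\Omega$ is not a polytope.
\begin{enumerate}[\rm(i)]
\item If $\theta$ has an irrational entry, some $f\in\mathcal A_\theta$ satisfies \eqref{div} in $L_\infty(\T^d_\theta)$.
\item Some norm continuous $f:\T^d\to\cR$ satisfies \eqref{div} in $L_\infty(\T^d)\ot\cR$.
\item Some norm continuous, rapidly decreasing $f:\R^d\to\cR$ satisfies \eqref{div} in $L_\infty(\R^d)\ot\cR$.
\end{enumerate}
\end{thm}

Taking $\Omega$ to be the disc, we see that the noncommutative Luzin conjecture fails already in the plane, and on all the spaces $L_p$ at once. In particular, the order of the Bochner--Riesz means in the $L_2$ theorem of \cite{CXY} cannot be lowered to $0$. For polytopes, the maximal inequality reduces to the operator-valued Carleson inequality in one variable (Remark \ref{poly}), which we do not study here.

The failure can be seen quantitatively on matrix-valued functions. Here $\varphi$ is the Haar integral tensored with the normalized trace.

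\begin{thm}\label{t3}
There are absolute constants $c,\epsilon_0>0$ with the following property. For every large $\Lambda$ there is a matrix-valued trigonometric polynomial $F$ on $\T^2$, with $\|F\|_\infty\le1$ and spectrum in $\{|k|\le\Lambda\}$, whose circular sums satisfy
$$\max_{R\le\Lambda}\|e(S_RF)e\|_\infty\ge c\log\log\Lambda$$
for every projection $e$ with $\varphi(e^\perp)\le\epsilon_0$.
\end{thm}

For comparison, the noncommutative Menshov--Rademacher theorem \cite{DJ} bounds the weak type $(2,2)$ constant of $(S_R)_{R\le\Lambda}$ by a multiple of $\log\Lambda$. The size of our matrices grows with $\Lambda$, so the scalar Luzin conjecture is not affected.

\medskip

The proof of Theorem \ref{t1} has three parts. We first construct a contractive $N^N\times N^N$ matrix and an increasing family of truncations whose maximal norm is of order $\log N$. The rows fall into $N$ types, and each type undergoes a triangular truncation in its own tensor coordinate. The logarithm is that of the Hilbert matrix, familiar from the theory of orthogonal series and of the triangular projection \cite{Men,KP}. For a single Hilbert matrix it can be removed by a projection of small relative codimension. The tensor structure makes this impossible.

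We then show that a length function produces these truncations as soon as it has, along one fixed direction, $N$ slopes of very different sizes at points of one sphere. For a convex body this happens whenever there are infinitely many normal directions. For a nilpotent group we have to find such slopes for a polyhedral Carnot--Carath\'eodory distance, about which little regularity is known in high step. We do so by a dichotomy at a vertex of the polytope.

Finally, we transplant the matrix into the group algebra. This step is in the spirit of the transference between Schur and Fourier multipliers \cite{NR}. The additional point is that in type $\mathrm{II}_1$ the matrix coefficients can be absorbed into the algebra at a negligible cost in frequency.

Section 2 contains the preliminaries. Sections 3, 4 and 5 carry out the three parts above, and Section 6 proves Theorems \ref{t2} and \ref{t3}.

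\textbf{Notation:} $X\lesssim Y$ stands for $X\le CY$, where $C$ does not depend on the parameters being varied. We write $e^\perp=1-e$, and $M_n$ is the algebra of complex $n\times n$ matrices.

\section{Preliminaries}

\subsection{Maximal inequalities and almost uniform convergence}
Let $\cN$ be a von Neumann algebra with a normal faithful tracial state $\varphi$, and put $\|x\|_p=\varphi(|x|^p)^{1/p}$. A family of linear maps $(S_R)$ is of \emph{strong type} $(2,2)$ if for every $f\in L_2(\cN)$ there is a factorization
$$S_Rf=ay_Rb\quad\text{with}\quad \|a\|_4\sup_R\|y_R\|_\infty\|b\|_4\lesssim\|f\|_2 .$$
It is of \emph{weak type} $(p,p)$ if for every $f\in L_p(\cN)$ and $t>0$ there is a projection $e$ with
$$\sup_R\|e(S_Rf)e\|_\infty\le t\quad\text{and}\quad\varphi(e^\perp)\lesssim t^{-p}\|f\|_p^p .$$
Strong type $(2,2)$ implies weak type $(2,2)$ by Chebyshev's inequality.

We say that $x_R\to x$ b.a.u. if for every $\epsilon>0$ there is a projection $e$ with $\varphi(e^\perp)<\epsilon$ and $\|e(x_R-x)e\|_\infty\to0$. For a.u. convergence one requires $\|(x_R-x)e\|_\infty\to0$.

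\begin{rk}\label{bdd}
Let $f\in\cN$. Suppose that $S_Rf\to f$ b.a.u., or that $(S_R)$ is of weak type $(p,p)$ for some $p<\infty$. Then there are projections $e$ with $\varphi(e^\perp)$ arbitrarily small and $\limsup_R\|e(S_Rf)e\|_\infty<\infty$.
\end{rk}

\subsection{Twisted group algebras}\label{alg}
Let $\Gamma$ be a countable amenable group and $\kappa$ a unimodular $2$-cocycle. The algebra $VN_\kappa(\Gamma)$ is generated by unitaries with $\lambda(\gamma)\lambda(\eta)=\kappa(\gamma,\eta)\lambda(\gamma\eta)$, and it carries its canonical trace. We work in
$$\cN=\M\ot VN_\kappa(\Gamma),\qquad \M=\C\ \text{ or }\ \M=\cR .$$
The \emph{spectrum} of $f\sim\sum\hat f(\gamma)\otimes\lambda(\gamma)$ is the support of $\hat f$. A \emph{polynomial} is an element of $\cN$ with finite spectrum, and $\mathcal A$ denotes the norm closure of the polynomials. For a proper function $\ell:\Gamma\to[0,\infty)$ we put
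$$S_Rf=\sum_{\ell(\gamma)\le R}\hat f(\gamma)\otimes\lambda(\gamma).$$
We need three standard facts.

\begin{enumerate}[(F1)]
\item Two unital embeddings of $M_n$ into a finite von Neumann algebra are unitarily conjugate. Indeed, their minimal projections have the same center-valued trace.
\item The algebra $\cN$ is injective and has separable predual. If it is of type $\mathrm{II}_1$, it is therefore isomorphic to $\mathcal Z\ot\cR$, where $\mathcal Z$ is its center (\cite{Con}, \cite[Chapter XVI]{Tak}).
\item The algebra $\cN$ is of type $\mathrm{II}_1$ if it unitally contains an algebra of that type. This is so when $\M=\cR$, and for $L_\infty(\T^d_\theta)$ when $\theta$ has an irrational entry. It is also so for $VN(\Gamma)$ when $\Gamma$ is torsion-free, nilpotent and not abelian. Such a group contains the discrete Heisenberg group, whose algebra is a direct integral of rotation algebras, almost all of them irrational.
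\end{enumerate}

\subsection{Asymptotic cones of nilpotent groups}\label{cone}
We refer to \cite{Pan,Bre} for this subsection. Let $\Gamma_0$ be a finitely generated torsion-free nilpotent group. It is a cocompact lattice in a simply connected nilpotent Lie group, which we identify with its Lie algebra. Choose a decomposition $V_1\oplus\dots\oplus V_s$ of this algebra adapted to the lower central series. Let $\pi$ be the projection onto $V_1$, and let $\delta_t$ act on $V_k$ as multiplication by $t^k$.

As $q\to\infty$, the products $\delta_{1/q}(\delta_q\xi\cdot\delta_q\eta)$ converge locally uniformly to a new group law. The resulting group $G$ is a \emph{Carnot group}: its Lie algebra $\fg=\bigoplus V_k$ satisfies $[V_1,V_k]=V_{k+1}$, with $V_{s+1}=0$. It is abelian only if $\Gamma_0$ is. For both group laws, $\pi$ is a homomorphism.

For a sequence $(\gamma_q)_{q\ge1}$ in $\Gamma_0$, we write $\gamma_q\rightsquigarrow\xi$ if $\delta_{1/q}\gamma_q\to\xi\in G$. By cocompactness, every $\xi\in G$ is such a limit. Moreover,
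\begin{equation}\label{mult}
\gamma_q\rightsquigarrow\xi,\quad \eta_q\rightsquigarrow\eta
\quad\Longrightarrow\quad
\gamma_q\eta_q\rightsquigarrow\xi\eta,\quad\gamma_q^{-1}\rightsquigarrow\xi^{-1}.
\end{equation}
A \emph{gauge} is a continuous function $g$ on $G$, positive away from the identity, with $g(\delta_t\xi)=tg(\xi)$. A function $\ell$ on $\Gamma_0$ is \emph{asymptotic to} $g$ if $\ell(\gamma)/g(\gamma)\to1$ as $\gamma\to\infty$. In that case
\begin{equation}\label{asym}
\gamma_q\rightsquigarrow\xi\quad\Longrightarrow\quad \ell(\gamma_q)/q\to g(\xi).
\end{equation}

A symmetric convex body $K\subset V_1$ defines a norm $\|\cdot\|_K$ and the Carnot--Carath\'eodory gauge
$$g_K(\xi)=\min\int_0^1\|\zeta^{-1}\dot\zeta\|_K\,d\tau .$$
The minimum is over the absolutely continuous paths $\zeta$ from $1$ to $\xi$ with $\zeta^{-1}\dot\zeta\in V_1$. This gauge is subadditive and invariant under inversion. It satisfies $g_K(\xi)\ge\|\pi(\xi)\|_K$, with equality on $\exp V_1$.

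Now let $\Gamma$ have polynomial growth. By Gromov's theorem \cite{Gro}, it has a normal subgroup $\Gamma_0$ of finite index that is torsion-free and nilpotent. We use Pansu's theorem in the following form (\cite{Pan}, \cite[Section 6]{Bre}): \emph{the restriction to $\Gamma_0$ of the word length of $\Gamma$ is asymptotic to $g_K$, where}
$$K=\overline{\operatorname{conv}}\{\pi(\gamma)/|\gamma|:\gamma\in\Gamma_0\setminus\{1\}\}.$$
The next lemma is known; its second part is a case of Burago's theorem \cite{Bur}. We include the short proof.

\begin{lem}\label{polytope}
The set $K$ is a polytope. If $\Gamma_0=\Z^d$, then $|k|-\|k\|_K$ is bounded on $\Z^d$.
\end{lem}

\begin{proof}
Let $m$ be the index of $\Gamma_0$. Let $K'$ be the convex hull of the finite symmetric set of vectors $\pi(hwh^{-1})/|w|$, where $h$ runs over coset representatives and $w\in\Gamma_0$ satisfies $1\le|w|\le m$. The elements $hw^nh^{-1}$, $n\to\infty$, show that $K'\subset K$.

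By the pigeonhole principle, a geodesic word for $\gamma\in\Gamma_0\setminus\{1\}$ splits as $w_1ww_2$ with $w\in\Gamma_0$ and $1\le|w|\le m$. Then $\pi(\gamma)=\pi(w_1ww_1^{-1})+\pi(w_1w_2)$. Induction on $|\gamma|$ gives $\pi(\gamma)\in|\gamma|K'$. Hence $K=K'$ and $\|\pi(\gamma)\|_K\le|\gamma|$.

If $\Gamma_0=\Z^d$, write $k=\sum t_{h,w}\,hwh^{-1}$ with $t_{h,w}\ge0$ and $\sum t_{h,w}|w|=\|k\|_K$. The product of the elements $hw^{\lfloor t_{h,w}\rfloor}h^{-1}$ has length at most $\|k\|_K+O(1)$, and it lies at bounded distance from $k$.
\end{proof}

\section{Proof of Theorem \ref{t1}: a matrix model}

\subsection{The matrix and its truncations}
Fix $N\ge8$, and put $I=\{0,\dots,N-1\}$ and $D=N^N$. The columns of our matrix are indexed by $x\in I^N$, and the rows by
$$J=\{r=(i,\sigma,x'):1\le i\le N,\ \sigma\in I^{i-1},\ x'\in I^{N-i}\}.$$
Both sets have $D$ elements. We number the coordinates of $x'$ from $i+1$ to $N$, and call the pair $(r,x)$ \emph{admissible} if $x'_j=x_j$ for all $j>i$. For an admissible pair and $\rho\in I^N$, we write
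$$(r,x)\preceq\rho\quad\text{if}\quad(\sigma_1,\dots,\sigma_{i-1},x_i)\le(\rho_1,\dots,\rho_i)\ \text{ lexicographically}.$$
If a matrix $A$ is supported on the admissible pairs, let $A_\rho$ be the matrix that keeps the entries with $(r,x)\preceq\rho$ and is zero elsewhere.

\begin{prop}\label{model}
There are absolute constants $c_0,C_0>0$ with the following property. For every $N\ge8$ there are a real matrix $A$, supported on the admissible pairs, and a real orthonormal basis $(v_\rho)_{\rho\in I^N}$ of $\ell_2(I^N)$ such that
$$\|A\|\le1,\qquad\max_\rho\|A_\rho\|\le C_0\log N,\qquad
\frac1D\sum_\rho\langle A_\rho v_\rho,Av_\rho\rangle\ge c_0\log N .$$
\end{prop}

\begin{proof}
In $\ell_2(I)$ consider, for $a\in I$, the vectors
$$u=N^{-1/2}\mathbf 1_I,\qquad u_a=N^{-1/2}\mathbf 1_{\{0,\dots,a\}},\qquad
h_a(x)=\frac1N\cot\frac{\pi(a-x+\frac12)}N .$$
Let $H$ be the circulant matrix with rows $h_a$. Summing a geometric series gives
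$$\ii\cot\frac{\pi(l+\frac12)}N=\sum_{k=1}^{N-1}e^{\pi\ii k/N}e^{2\pi\ii kl/N}.$$
Thus $Hu=0$, and the other eigenvalues of $H$ are unimodular. Hence $H^*H=HH^*=1-uu^*$. It follows that the vectors $v_a=h_a+N^{-1/2}u$ form an orthonormal basis, with
\begin{equation}\label{ip}
\langle v_a,h_a\rangle=\|h_a\|^2=1-\tfrac1N,\qquad\langle v_a,u\rangle=N^{-1/2}.
\end{equation}
We also have
\begin{equation}\label{ip2}
\langle v_a,u_a\rangle\ge\langle h_a,u_a\rangle=N^{-1/2}L_a,\qquad
L_a=\frac1N\sum_{l=0}^a\cot\frac{\pi(l+\frac12)}N .
\end{equation}
The terms of the last sum are nonnegative for $l\le(N-1)/2$, and they change sign under $l\mapsto N-1-l$. Comparing $\cot t$ with $1/t$, we obtain $0\le L_a\lesssim\log N$ for all $a$, and $L_a\gtrsim\log N$ for $N/4\le a\le N/2-1$. In particular,
\begin{equation}\label{mean}
\frac1N\sum_{a\in I}L_a\gtrsim\log N .
\end{equation}

Let $A$ be the matrix whose rows with first index $i$ form the operator
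$$H^{\otimes(i-1)}\otimes u^*\otimes1^{\otimes(N-i)}:\ell_2(I^N)\to\ell_2(I^{i-1}\times I^{N-i}).$$
It is supported on the admissible pairs. It is a contraction, because
$$A^*A=\sum_{i=1}^N(1-uu^*)^{\otimes(i-1)}\otimes uu^*\otimes1^{\otimes(N-i)}=1-(1-uu^*)^{\otimes N}.$$

Fix $\rho$ and put $v_\rho=v_{\rho_1}\otimes\dots\otimes v_{\rho_N}$. The row $(i,\sigma,x')$ of $A_\rho$ equals that of $A$ if $\sigma<(\rho_1,\dots,\rho_{i-1})$, and it vanishes if $\sigma>(\rho_1,\dots,\rho_{i-1})$. For each $i$, the rows with $\sigma=(\rho_1,\dots,\rho_{i-1})$ form the contraction
$$W_i=h_{\rho_1}^*\otimes\dots\otimes h_{\rho_{i-1}}^*\otimes u_{\rho_i}^*\otimes1^{\otimes(N-i)} .$$
The rows that are kept entirely make a nonnegative contribution to $\langle A_\rho v_\rho,Av_\rho\rangle$. So \eqref{ip} and \eqref{ip2} give
$$\langle A_\rho v_\rho,Av_\rho\rangle\ge\sum_{i=1}^N\Big(1-\frac1N\Big)^{2(i-1)}
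\langle v_{\rho_i},u_{\rho_i}\rangle\langle v_{\rho_i},u\rangle
\ge\frac{1}{8N}\sum_{i=1}^NL_{\rho_i}.$$
Averaging over $\rho$ and using \eqref{mean} proves the lower bound.

For the upper bound, let $q_0=1$, and let $q_i$ be the orthogonal projection onto $h_{\rho_1}\otimes\dots\otimes h_{\rho_i}\otimes\ell_2(I^{N-i})$. These projections decrease, and
$$W_i=W_iq_{i-1},\qquad\|W_iq_i\|\le\frac{\langle h_{\rho_i},u_{\rho_i}\rangle}{\|h_{\rho_i}\|}=\frac{L_{\rho_i}}{\sqrt{N-1}} .$$
For a unit vector $\xi$ we therefore have $\|W_i\xi\|\le\|(q_{i-1}-q_i)\xi\|+L_{\rho_i}/\sqrt{N-1}$. Consequently,
$$\|A_\rho\xi\|\le\|A\xi\|+\Big(\sum_{i=1}^N\|W_i\xi\|^2\Big)^{1/2}\le2+\sqrt2\max_aL_a\lesssim\log N. \qedhere$$
\end{proof}

\subsection{Compression by projections}
From now on we identify both $J$ and $I^N$ with $\{1,\dots,D\}$, so that $A\in M_D$. The upper and lower bounds in Proposition \ref{model} have the same order. This makes the lower bound stable under compression.

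\begin{lem}\label{crit}
Let $M_D\subset\cN$ be a unital inclusion, and let $P,Q\in\cN$ be unitaries. Let $x_\rho\in\cN$ satisfy $\|x_\rho-PA_\rho Q\|_2\le1/D$ for all $\rho$. If $a\in\cN$ is a selfadjoint contraction commuting with $P$, $Q$ and $M_D$, then every projection $e\in\cN$ satisfies
$$\max_\rho\|ex_\rho e\|_\infty\ge\big(c_0\varphi(a^2)-2C_0\|e-a\|_2\big)\log N-1 .$$
\end{lem}

\begin{proof}
Put $p_\rho=v_\rho v_\rho^*$, $\alpha_\rho=PAp_\rho$ and $\beta_\rho=Q^*p_\rho$. Then $\sum\alpha_\rho\alpha_\rho^*\le1$ and $\sum\beta_\rho\beta_\rho^*=1$. By the Cauchy--Schwarz inequality, for all $b,b',y_\rho\in\cN$,
\begin{equation}\label{cs}
\Big|\sum_\rho\varphi(\alpha_\rho^*\,b\,y_\rho\,b'\beta_\rho)\Big|\le\|b\|_2\|b'\|_2\max_\rho\|y_\rho\|_\infty .
\end{equation}
Consider the bilinear form $\Phi(b,b')=\sum_\rho\varphi(\alpha_\rho^*\,b\,PA_\rho Q\,b'\beta_\rho)$. The commutation hypothesis gives
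$$\Phi(a,a)=\sum_\rho\varphi(a^2p_\rho A^*A_\rho p_\rho)
=\frac{\varphi(a^2)}D\sum_\rho\langle A_\rho v_\rho,Av_\rho\rangle\ge c_0\varphi(a^2)\log N .$$
By \eqref{cs},
$$|\Phi(e,e)-\Phi(a,a)|=|\Phi(e-a,e)+\Phi(a,e-a)|\le2C_0\|e-a\|_2\log N .$$
Replacing $PA_\rho Q$ by $x_\rho$ changes each of the $D$ terms of $\Phi(e,e)$ by at most $1/D$. So \eqref{cs}, with $b=b'=1$ and $y_\rho=ex_\rho e$, gives $|\Phi(e,e)|\le\max_\rho\|ex_\rho e\|_\infty+1$.
\end{proof}

We fix $\epsilon_0=(c_0/4C_0)^2$. With $a=1$, the lemma yields
\begin{equation}\label{large}
\max_\rho\|ex_\rho e\|_\infty\ge\tfrac12c_0\log N-1\qquad\text{whenever }\varphi(e^\perp)\le\epsilon_0 .
\end{equation}

\section{Proof of Theorem \ref{t1}: slopes of the distance function}

\subsection{Reduction to a condition on differentials}
The following property says that the sublevel sets of a function reproduce the truncations of Section 3.

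\begin{defi}
A function $g$ on a group $G$ has the \emph{order property} if the following holds for every $N\ge8$. There are elements $\gamma_r,\eta_x\in G$ ($r\in J$, $x\in I^N$) and numbers $t_\rho>0$ ($\rho\in I^N$) such that, for every admissible pair $(r,x)$ and every $\rho$,
\begin{equation}\label{order}
0<g(\gamma_r\eta_x)<t_\rho\ \text{ if }(r,x)\preceq\rho,\qquad g(\gamma_r\eta_x)>t_\rho\ \text{ otherwise}.
\end{equation}
\end{defi}

Let $G$ be a Lie group with Lie algebra $\fg$. If $g$ is differentiable at $\xi$, its left differential $\mu_\xi\in\fg^*$ is given by $\mu_\xi(z)=\frac d{dt}g(\xi\exp tz)|_{t=0}$. Put
$$\mathcal D(g)=\{\mu_\xi:\ g\text{ is differentiable at }\xi,\ g(\xi)=1\}.$$

\begin{lem}\label{slope}
Suppose that $\mathcal D(g)$ is unbounded, or that it is not contained in finitely many lines through the origin. Then $g$ has the order property.
\end{lem}

\begin{proof}
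We first find $z\in\fg$ and $\mu_n\in\mathcal D(g)$ such that the numbers $\mu_n(z)$ are positive and tend to $0$ or to $\infty$. This is clear if $\mathcal D(g)$ is unbounded. Otherwise, take nonzero $\mu_n$ on distinct lines with $\mu_n/|\mu_n|\to\nu$. At most one $\mu_n$ vanishes on $\ker\nu$. Hence there is a vector $z$, belonging up to sign to a fixed basis of $\ker\nu$, with $\mu_n(z)>0$ for infinitely many $n$. Since the $\mu_n$ are bounded, $\mu_n(z)\to0$.

Fix $N$ and put $B=8N$. By the above, there are points $\xi_1,\dots,\xi_N$ with $g(\xi_i)=1$ whose slopes $a_i=\mu_{\xi_i}(z)$ satisfy
$$0<a_{i+1}\le B^{-2}a_i .$$
Put $b_i=a_iB^i$, so that $b_{i+1}\le b_i/B$. For $r=(i,\sigma,x')$ and $x,\rho\in I^N$, define
$$X_x=\sum_{j=1}^NB^jx_j,\qquad T_\rho=\sum_{j=1}^Nb_j\rho_j,\qquad
Y_r=\sum_{j<i}b_j\sigma_j-\frac{b_i}2-a_i\sum_{j>i}B^jx'_j .$$
If $(r,x)$ is admissible, then
\begin{equation}\label{digits}
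Y_r+a_iX_x-T_\rho=\sum_{j<i}b_j(\sigma_j-\rho_j)+b_i\big(x_i-\rho_i-\tfrac12+\vartheta\big),
\end{equation}
where $b_i\vartheta=a_i\sum_{j<i}B^jx_j-\sum_{j>i}b_j\rho_j$. Both of the last two terms lie in $[0,b_i/8]$, so $|\vartheta|\le1/8$.

The coefficients of $b_1,\dots,b_i$ in \eqref{digits} have modulus at most $N$. The first nonzero one, say that of $b_l$, has modulus at least $3/8$. The later terms contribute at most $b_lN/(B-1)\le b_l/7$. Therefore \eqref{digits} has modulus at least $b_N/5$, and it is negative exactly when $(r,x)\preceq\rho$.

Choose $w_i\in\fg$ with $\mu_{\xi_i}(w_i)=1$, and set
\begin{equation}\label{points}
\gamma_r=\xi_i\exp(\varepsilon Y_rw_i),\qquad\eta_x=\exp(\varepsilon X_xz),\qquad t_\rho=1+\varepsilon T_\rho .
\end{equation}
Then $g(\gamma_r\eta_x)=1+\varepsilon(Y_r+a_iX_x)+o(\varepsilon)$. Thus \eqref{order} holds for small $\varepsilon>0$.
\end{proof}

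\subsection{Polyhedral Carnot--Carath\'eodory gauges}
This is the step at which the geometry of non-abelian groups enters.

\begin{prop}\label{carnot}
Let $G$ be a non-abelian Carnot group, and let $K\subset V_1$ be a symmetric polytope with nonempty interior. Then $g=g_K$ has the order property.
\end{prop}

\begin{proof}
Fix a Euclidean norm $|\cdot|$ on $\fg$ and a vertex $v$ of $K$. Consider the graded subspace
$$\fm=\bigoplus_{k=1}^s(\ad v)^{k-1}V_1 .$$
We claim that if $\pi(n)=0$ and $g(n\exp v)=1+\beta\le2$, then
\begin{equation}\label{cusp}
|\log n|\lesssim\beta\qquad\text{and}\qquad\operatorname{dist}(\log n,\fm)\lesssim\beta^2 .
\end{equation}

To see this, choose $\nu\in V_1^*$ with $\nu(v)=1$ and $\nu<1$ at the other vertices. Every $w\in V_1$ is a nonnegative combination of vertices with total weight $\|w\|_K$. It follows that
$$|w-\nu(w)v|\lesssim\|w\|_K-\nu(w),\qquad|\nu(w)|\le\|w\|_K .$$
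Let $\zeta$ be a minimizing path from $1$ to $n\exp v$, and put
$$w=\zeta^{-1}\dot\zeta,\qquad x(\tau)=\int_0^\tau\nu(w),\qquad n(\tau)=\zeta(\tau)\exp(-x(\tau)v).$$
Then $|x|\le2$, $x(1)=1$ and $n(1)=n$. The velocity
$$a(\tau)=n(\tau)^{-1}\dot n(\tau)=e^{x(\tau)\ad v}\big(w-\nu(w)v\big)$$
takes its values in $\fm$, and $\int_0^1|a|\lesssim\beta$. In exponential coordinates, $\log n=\int_0^1a+O(\beta^2)$. This proves \eqref{cusp}. In particular,
\begin{equation}\label{unique}
\pi(\xi)=v\ \text{ and }\ g(\xi)=1\quad\Longrightarrow\quad\xi=\exp v .
\end{equation}

\emph{Case 1: $\fm\ne\fg$.} Let $k\ge2$ be the largest integer with $V_k\not\subset\fm$, and take $Y\in V_k\setminus\fm$. By maximality, $[v,Y]=(\ad v)^kw$ for some $w\in V_1$. The vector $Z=Y-(\ad v)^{k-1}w$ then lies in $V_k\setminus\fm$ and commutes with $v$.

Consider the restriction of $g$ to the subgroup $\exp(\R v+\R Z)\cong\R^2$, that is,
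$$h(x,t)=g(\exp(xv+tZ)).$$
This function is $1$-Lipschitz in $x$, and $h(x,t)=t^{1/k}h(xt^{-1/k},1)$ for $t>0$. Hence it is locally Lipschitz on the half-plane $t>0$.

Suppose that $\mathcal D(h)$ is bounded. By homogeneity, $|\partial_th|\lesssim h^{1-k}$ almost everywhere on that half-plane. Since $h$ is continuous and $h(1,0)=1$, we get $h(1,t)-1\lesssim t$ for small $t>0$. But \eqref{cusp}, with $n=\exp(tZ)$, gives $h(1,t)-1\gtrsim\sqrt t$. So $\mathcal D(h)$ is unbounded. By Lemma \ref{slope}, $h$ has the order property, and therefore so does $g$.

\smallskip

\emph{Case 2: $\fm=\fg$.} We first show that $g$ is Lipschitz near $\exp v$ in the Euclidean sense. Given $\xi$, cut a minimizing path into $s$ pieces of equal length. This gives $\xi=\xi_1\cdots\xi_s$ with $g(\xi_j)=g(\xi)/s$. As $\xi\to\exp v$, each $\xi_j$ tends to $\exp(v/s)$. Indeed, at any limit point the vectors $s\pi(\xi_j)$ lie in $K$ and have average $v$. So they all equal $v$, and \eqref{unique} applies after a dilation.

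Consider the map
$$V_1^s\to G,\qquad(w_1,\dots,w_s)\mapsto\exp(w_1)\xi_1\exp(w_2)\xi_2\cdots\exp(w_s)\xi_s .$$
When all the $\xi_j$ equal $\exp(v/s)$, the range of its differential at $0$ is a right translate of
$$\sum_{j=0}^{s-1}e^{(j/s)\ad v}V_1 .$$
By Vandermonde's determinant this sum is $\fm=\fg$. We apply the implicit function theorem with the $\xi_j$ as parameters. For $\xi,\xi'$ near $\exp v$, the map takes the value $\xi'$ at a point with $\sum\|w_j\|_K\lesssim|\log\xi'-\log\xi|$. By subadditivity, $g(\xi')\le g(\xi)+\sum\|w_j\|_K$. Hence $g$ is Lipschitz on a neighborhood $U$ of $\exp v$.

Suppose now that $\mathcal D(g)\subset\R\nu_1\cup\dots\cup\R\nu_m$, with all $\nu_j\ne0$. Let $g$ be differentiable at $\xi$, with $g(\xi)=1$. By homogeneity, $\mu_\xi\ne0$. Since $g$ is invariant under inversion, it is differentiable at $\xi^{-1}$, and
$$\mu_{\xi^{-1}}=-\mu_\xi\circ\Ad(\xi^{-1}).$$
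So if $\mu_\xi\in\R\nu_j$, then for some $l$ the point $\xi$ belongs to
$$E_{jl}=\{\xi\in G:\nu_j\circ\Ad(\xi^{-1})\in\R\nu_l\}.$$
The coadjoint action is unipotent, so the line $\R\nu_j$ and the vector $\nu_j$ have the same stabilizer. The set $E_{jl}$ is either empty or a coset of this stabilizer. In the second case its codimension is the rank of the skew form $\nu_j([\cdot,\cdot])$. This rank is at least $2$ unless $\nu_j$ vanishes on $[\fg,\fg]$.

The union of all dilates of a submanifold of codimension at least $2$ is a null set. Also, dilations preserve both differentiability and the vanishing of the differential on $[\fg,\fg]$. By Rademacher's theorem, $\mu_\xi$ therefore exists and vanishes on $[\fg,\fg]$ for almost every $\xi\in U$. Take $0\ne Z\in[\fg,\fg]$. Since $g$ is Lipschitz on $U$, we obtain $g(\exp v\exp tZ)=1$ for all small $t$. This contradicts \eqref{unique}.

Thus $\mathcal D(g)$ is not contained in finitely many lines, and Lemma \ref{slope} applies.
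\end{proof}

\begin{rk}
The two cases correspond to the segment $\exp([0,1]v)$ being abnormal or not. A square root cusp at the end of an abnormal segment was used by Breuillard and Le Donne \cite{BL} in their study of the rate in Pansu's theorem. The Lipschitz estimate in Case 2 is an instance of a result of Le Donne and Nicolussi Golo \cite{LN}.
\end{rk}

\section{Proof of Theorem \ref{t1}: transference and conclusion}

\subsection{From the order property to divergence}
We use the notation of Subsections \ref{alg} and \ref{cone}.

\begin{prop}\label{trans}
Let $\Gamma_0$ be finitely generated, torsion-free and nilpotent, and suppose that $\cN=\M\ot VN_\kappa(\Gamma_0)$ is of type $\mathrm{II}_1$. Let $\ell$ be asymptotic to a gauge $g$ with the order property. Then there is $f\in\mathcal A$ such that
$$\limsup_{R\to\infty}\|e(S_Rf)e\|_\infty=\infty$$
in each of the following cases:
\begin{enumerate}[\rm(a)]
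\item $e$ is a nonzero projection of $\cN$;
\item $e$ is a projection with $\varphi(e^\perp)\le\epsilon_0$ in a finite von Neumann algebra that contains $\cN$ unitally and whose trace extends that of $\cN$.
\end{enumerate}
The upper limit may be taken over the radii $R$ such that $|\ell-R|\ge1$ on the spectrum of $f$.
\end{prop}

\begin{proof}
By (F2) we may write $\cN=\mathcal Z\ot\cR$. Choose increasing unital subalgebras $M_{2^n}\subset\cR$ with weakly dense union, and put $\cN_n=\mathcal Z\otimes M_{2^n}$.

\smallskip

\emph{Step 1: one block.} Fix $n$, an integer $N\ge8$ and a number $R_0$. Choose a unital copy of $M_D$ in $\cR$ that commutes with $M_{2^n}$, and let $E_{rx}$ be its matrix units. We shall construct a polynomial $F$, radii $R_\rho>R_0$ and unitaries $P,Q\in\cN$ commuting with $\cN_n$ such that
\begin{equation}\label{block}
\|F\|_\infty\le1,\qquad\|S_{R_\rho}F-PA_\rho Q\|_2\le1/D\quad(\rho\in I^N).
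\end{equation}
In addition, $\ell>R_0$ and $|\ell-R_\rho|\ge1$ will hold on the spectrum of $F$.

Let $\omega$ be a free ultrafilter on the positive integers, and let $\cN^\omega$ be the tracial ultrapower. Let $\mathcal P$ be the set of norm bounded sequences of polynomials $(y_q)$ such that the image under $\delta_{1/q}$ of the spectrum of $y_q$ shrinks to the identity of $G$. By \eqref{mult}, $\mathcal P$ is a $*$-algebra. Let $\mathcal B\subset\cN^\omega$ be the weak closure of its image.

Take $\gamma_r,\eta_x,t_\rho$ as in \eqref{order}, and choose sequences $\gamma_{r,q}\rightsquigarrow\gamma_r$ and $\eta_{x,q}\rightsquigarrow\eta_x$ in $\Gamma_0$. They define unitaries
$$U_r=(\lambda(\gamma_{r,q}))_q,\qquad U'_x=(\lambda(\eta_{x,q}))_q$$
of $\cN^\omega$. For each fixed $h\in\Gamma_0$, \eqref{mult} gives $\gamma_{r,q}h\gamma_{r,q}^{-1}\rightsquigarrow1$ and $\eta_{x,q}^{-1}h\eta_{x,q}\rightsquigarrow1$. Hence $\mathcal B$ contains $\cN$, $U_r\cN U_r^*$ and $U_x'^*\cN U'_x$.

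We apply (F1) in $\mathcal B$ to $M_{2^n}\otimes M_D$ and its conjugates. This gives unitaries $y_r,z_x\in\mathcal B$ such that $y_rU_r$ and $U'_xz_x$ commute with $M_{2^n}\otimes M_D$. Therefore
$$P_\omega=\sum_rE_{rr}\,y_rU_r,\qquad Q_\omega=\sum_xE_{xx}\,U'_xz_x$$
are unitaries commuting with $M_{2^n}$. For every $T\in M_D$ they satisfy
\begin{equation}\label{fact}
P_\omega TQ_\omega=\sum_{r,x}T_{rx}\,(E_{r1}y_r)\,U_rU'_x\,(z_xE_{1x}).
\end{equation}
Since $M_{2^n}'\cap\cN^\omega=(M_{2^n}'\cap\cN)^\omega$, we can lift $P_\omega$ and $Q_\omega$ to sequences of unitaries $P_q,Q_q\in\cN$ commuting with $\cN_n$.

The row $(E_{r1}y_r)_r$ and the column $(z_xE_{1x})_x$ have entries in $\mathcal B$ and norm one. We use Kaplansky's density theorem, together with the fact that a surjective $*$-homomorphism maps the open unit ball onto the open unit ball. They show that this row and this column can be approximated in $L_2(\cN^\omega)$, as closely as we wish, by a row $(y_{r,q})_r$ and a column $(z_{x,q})_x$ with entries in $\mathcal P$ that have norm at most one for every $q$. Define
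$$\Psi_q(T)=\sum_{r,x}T_{rx}\,y_{r,q}\,\lambda(\gamma_{r,q})\lambda(\eta_{x,q})\,z_{x,q}.$$
This is the product of the row, a diagonal unitary matrix, the matrix $T$, another diagonal unitary matrix and the column. So $\|\Psi_q(T)\|_\infty\le\|T\|$. If the approximation is close enough, \eqref{fact} shows that
\begin{equation}\label{close}
\max_\rho\|\Psi_q(A_\rho)-P_qA_\rho Q_q\|_2\le1/D
\end{equation}
for all $q$ in some member of $\omega$.

By \eqref{mult} and \eqref{asym}, $\ell/q$ tends to $g(\gamma_r\eta_x)$ uniformly on the spectrum of the $(r,x)$ term of $\Psi_q(A)$. Only admissible pairs occur in this sum. So the strict inequalities \eqref{order} give
$$S_{qt_\rho}\Psi_q(A)=\Psi_q(A_\rho)$$
for all $\rho$ and all large $q$. They also give $qt_\rho>R_0$, as well as $\ell>R_0$ and $|\ell-qt_\rho|\ge1$ on the spectrum of $\Psi_q(A)$. Choose such a $q$ that satisfies \eqref{close}. Then $F=\Psi_q(A)$, $R_\rho=qt_\rho$, $P=P_q$ and $Q=Q_q$ have the required properties.

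\smallskip

\emph{Step 2: summing the blocks.} For $n=1,2,\dots$, apply Step 1 with an integer $N_n$ such that $\log N_n\ge4^n$, and call the resulting polynomial $F_n$. At stage $n$, take $R_0\ge n$ so large that $R_0-1$ exceeds all earlier radii and all values of $\ell$ on the earlier spectra. Put
$$f=\sum_{n\ge1}2^{-n}F_n\in\mathcal A .$$
If $R$ is a radius of stage $n$, then $|\ell-R|\ge1$ on the spectrum of $f$, and
$$S_Rf=\sum_{j<n}2^{-j}F_j+2^{-n}S_RF_n .$$
The first sum has norm at most one. Let $a$ be a selfadjoint contraction in $\cN_n$. By \eqref{block} and Lemma \ref{crit}, some radius $R$ of stage $n$ satisfies
$$\|e(S_Rf)e\|_\infty\ge2^{-n}\big(c_0\varphi(a^2)-2C_0\|e-a\|_2\big)\log N_n-2 .$$

In case (a), let $a$ be the conditional expectation of $e$ onto $\cN_n$. Then $\|e-a\|_2\to0$ and $\varphi(a^2)\to\varphi(e)>0$. In case (b), apply the lemma in the larger algebra with $a=1$, as in \eqref{large}. In both cases the right-hand side tends to infinity.
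\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{t1}]
It is clear that (ii) implies (iii) and (iv).

Suppose that $\Gamma$ is not virtually abelian, and let $\Gamma_0$ be as in Subsection \ref{cone}. Then $\Gamma_0$ and its Carnot group $G$ are not abelian, and $VN(\Gamma_0)$ is of type $\mathrm{II}_1$ by (F3). Let $\ell$ be the restriction of the word length to $\Gamma_0$. By Pansu's theorem and Lemma \ref{polytope}, $\ell$ is asymptotic to $g_K$ for a polytope $K$. This gauge has the order property by Proposition \ref{carnot}.

Proposition \ref{trans}(b) now gives $f\in C_r^*(\Gamma_0)\subset C_r^*(\Gamma)$ such that $\limsup_R\|e(S_Rf)e\|_\infty=\infty$ for every projection $e\in VN(\Gamma)$ with $\varphi(e^\perp)\le\epsilon_0$. By Remark \ref{bdd}, both (iii) and (iv) fail. If $\Gamma$ itself is torsion-free and nilpotent, we take $\Gamma_0=\Gamma$, and \eqref{div} follows from Proposition \ref{trans}(a).

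It remains to prove that (i) implies (ii). We may assume that $\Gamma$ is infinite. Let $\Gamma_0=\Z^d$ be a normal subgroup of finite index, with coset representatives $h_1,\dots,h_m$. Write $f=\sum_jf_j\lambda(h_j)$ with $f_j\in L_2(\T^d)$. Then
$$S_Rf=\sum_{j=1}^m(S_{R,j}f_j)\lambda(h_j),$$
where $S_{R,j}$ is the Fourier projection onto $\{k:|kh_j|\le R\}$. It suffices to consider integers $R\ge0$.

Let $S_R^K$ be the Fourier projection onto $RK$. By Lemma \ref{polytope}, the multiplier of $S_{R,j}-S_R^K$ is supported where $\big|\|k\|_K-R\big|\lesssim1$. Therefore
$$\sum_{R\ge0}\|S_{R,j}f_j-S_R^Kf_j\|_2^2\lesssim\|f_j\|_2^2 .$$
By Carleson's theorem for polytopes \cite{Car,Fef}, the maximal operator $\sup_R|S_R^K\cdot|$ is bounded on $L_2(\T^d)$. Hence $S_{R,j}f_j\to f_j$ almost everywhere, and the function $\sum_j\sup_R|S_{R,j}f_j|$ has $L_2$-norm $\lesssim\|f\|_2$.

The finite group $\Gamma/\Gamma_0$ acts on $\T^d$ preserving the measure, and bounded invariant functions are central in $VN(\Gamma)$. Let $b$ be the sum of the images of the last maximal function under this action. Then $\|b\|_2\lesssim\|f\|_2$ and $S_Rf=b^{1/2}y_Rb^{1/2}$ with $\|y_R\|_\infty\le m$. This is the strong type $(2,2)$ estimate. By Egorov's theorem, there are invariant sets of measure arbitrarily close to one on which all the $S_{R,j}f_j$ converge uniformly. Their indicators are central projections, and they give the a.u. convergence.
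\end{proof}

\section{Proof of Theorems \ref{t2} and \ref{t3}}

\begin{proof}[Proof of Theorem \ref{t2}]
Take $\Gamma_0=\Z^d$ and $G=\R^d$, and let $\ell=g$ be the Minkowski functional of $\Omega$. It is convex, so it is differentiable on a dense set. At each point $\xi$ of this set, $\mu_\xi\le g$ and $\mu_\xi(\xi)=g(\xi)$. In particular $\max_\Omega\mu_\xi=1$, so a line through the origin contains at most two elements of $\mathcal D(g)$.

If $\mathcal D(g)$ were finite, then $g=\max_{\mu\in\mathcal D(g)}\mu$ would hold on a dense set, hence everywhere, and $\Omega$ would be a polytope. So $g$ has the order property by Lemma \ref{slope}. Assertions (i) and (ii) now follow from (F3) and Proposition \ref{trans}(a). For (i), take $\M=\C$ and $\kappa(k,l)=e^{\pi\ii\langle k,\theta l\rangle}$. For (ii), take $\M=\cR$ and $\kappa=1$.

For (iii), regard the function $f$ from (ii) as a periodic function on $\R^d$. Let $\chi$ be a strictly positive Schwartz function whose Fourier support is so small that $|g(k+\xi)-g(k)|<1$ for all $k$ and all $\xi\in\operatorname{supp}\hat\chi$. For instance, convolve a Gaussian with $|\psi|^2$, where $\hat\psi\neq0$ is smooth and supported near $0$. Then $S_R(\chi f)=\chi S_Rf$ whenever $|g-R|\ge1$ on the spectrum of $f$.

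Given a projection $e\ne0$ in $L_\infty(\R^d)\ot\cR$, choose a unit cube on which $e$ does not vanish identically. On this cube $\chi$ is bounded below. Identifying the cube with $\T^d$, the last assertion of Proposition \ref{trans} shows that $\chi f$ satisfies \eqref{div}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We make the proof of Lemma \ref{slope} explicit for the Euclidean norm on $\R^2$. Take
$$z=(1,0),\qquad a_i=B^{-2i},\qquad w_i=\xi_i=\Big(a_i,\sqrt{1-a_i^2}\Big),\qquad\varepsilon=B^{-3N-3}.$$
Then $b_N=B^{-N}$ and $|Y_r\xi_i+X_xz|\le B^{N+1}$. For a unit vector $\xi$ and any $h\in\R^2$,
$$0\le|\xi+h|-1-\langle\xi,h\rangle\le\tfrac12|h|^2 .$$
So for the points \eqref{points}, the error in the expansion of $|\gamma_r+\eta_x|$ is at most $\varepsilon b_N/(2B)$. Hence \eqref{order} holds, with
$$\big||\gamma_r+\eta_x|-t_\rho\big|\ge\varepsilon b_N/6=B^{-4N-3}/6 .$$

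Put $q=B^{4N+4}$, and let $k_r,l_x\in\Z^2$ be lattice points nearest to $q\gamma_r,q\eta_x$. The two rounding errors add up to at most $\sqrt2<B/6$. For admissible pairs, it follows that $|k_r+l_x|\le qt_\rho$ exactly when $(r,x)\preceq\rho$. For $t\in\T^2$, define
$$P(t)=\operatorname{diag}\big(e^{2\pi\ii\langle k_r,t\rangle}\big),\qquad
Q(t)=\operatorname{diag}\big(e^{2\pi\ii\langle l_x,t\rangle}\big),\qquad F=PAQ .$$
Then $\|F\|_\infty\le1$ and $S_{qt_\rho}F=PA_\rho Q$. All the frequencies and radii involved have size at most $2q$.

Given $\Lambda$, take the largest $N$ with $2(8N)^{4N+4}\le\Lambda$. Then $\log N\gtrsim\log\log\Lambda$, and the theorem follows from \eqref{large}.
\end{proof}

\begin{rk}\label{poly}
For a polytope $\Omega$, Fefferman's reduction to one variable remains available. Split $\Z^d$ into finitely many cones, on each of which $g$ equals a linear form $\mu$. For a polynomial $f$ with spectrum in one cone, choose $w\in\Z^d$ such that $\mu(k)<\mu(l)$ implies $\langle w,k\rangle<\langle w,l\rangle$ on that spectrum. Each $S_Rf$ is then the value at $0$ of a one-sided partial sum of the operator-valued function
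$$t\mapsto\sum_ke^{2\pi\ii t\langle w,k\rangle}\hat f(k)\otimes\lambda(k),\qquad t\in\T .$$
The values at other points $t$ are obtained by applying trace-preserving automorphisms. So the strong type $(2,2)$ estimate for $\Omega$ would follow from the same estimate for operator-valued functions on $\T$. By Theorem \ref{t2}, polytopes are the only convex bodies for which such an estimate can hold.
\end{rk}

\end{document}
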